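\documentclass{amsart}

\title{Unoriented String Topology and Simple Homotopy Type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\usepackage{amssymb, hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{const}[thm]{Construction}

\numberwithin{equation}{section}

\newcommand{\p}{\partial}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbF}{\mathbb{F}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\Wh}{\operatorname{Wh}}
\newcommand{\DT}{\operatorname{DT}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\cut}{\operatorname{cut}}
\newcommand{\spl}{\operatorname{split}}

\begin{document}

\begin{abstract}
The loop product of a closed manifold depends only on its homotopy type, and the loop coproduct only on its simple homotopy type.  We show that string topology sees more than this.  The coproduct commutes with reversal of loops, and so extends to the Borel equivariant homology of the free loop space.  In every dimension $n \geq 4$ the extended operation distinguishes simple homotopy equivalent manifolds.  In dimension four it classifies a family of mapping tori of lens spaces up to diffeomorphism.  We also prove a transformation formula for $h$-cobordisms, governed by the torsion of the cobordism and not by that of the induced homotopy equivalence.  For each $n \geq 5$ it yields infinitely many $n$-manifolds which are $h$-cobordant and simple homotopy equivalent, but have pairwise different string topology.
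\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
\subsection{String Topology}
Write $LM$ for the free loop space of a closed, connected, smooth $n$-manifold $M$.  The operations of string topology \cite{cs99} are defined by intersecting chains in $M$, and one of the founding questions of the subject is how much of the manifold they remember.  Sullivan conjectured that the full collection of operations is not a homotopy invariant \cite[Postscript]{sul07}.

The loop product was soon found to be homotopy invariant \cite{cks08, cra08, gs08}.  Royer \cite{roy13} gives a conceptual reason.  He identifies the generalized string topology functor, which produces the ring spectrum $LM^{-TM}$ of \cite{cj02}, with a twisted form of Koszul duality between $\Sigma^\infty_+ \Omega M$ and the Spanier-Whitehead dual of $M$.  The only geometric input left in that description is the stable normal spherical fibration.

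The loop coproduct $\vee$ of Sullivan \cite{sul04} and Goresky-Hingston \cite{gh09} behaves differently.  Naef \cite{nae21} showed that it distinguishes two homotopy equivalent lens spaces; see also \cite{nrw23}, and \cite{sum26} for the string cobracket.  Naef-Safronov \cite{ns24} and Kenigsberg-Porcelli \cite{kp24} then proved that a homotopy equivalence changes $\vee$ by a term determined by its Whitehead torsion.  In particular, the product, the circle action and the coproduct all depend only on the (oriented) simple homotopy type.  This leaves the next form of Sullivan's question: can string topology tell apart two manifolds of the same simple homotopy type?  We show that it can.

\subsection{Reversing the Loops}
The group $C$ of order two acts on $LM$ by running loops backwards.  Write $H^C_*$ for Borel equivariant homology with coefficients in $\bbF_2$.  If we cut a loop at two times placed symmetrically about its basepoint, then every step in the construction of $\vee$ commutes with reversal.  With no further choices, we obtain an operation
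\begin{equation*}
\nabla \colon H^C_k (LM, M) \to H^C_{k+1-n} (LM \times LM, \, M \times LM \cup LM \times M),
\end{equation*}
which we call the unoriented coproduct.  A homotopy equivalence $f$ \emph{preserves} $\nabla$ if $(Lf \times Lf)_* \circ \nabla = \nabla \circ Lf_*$.  Diffeomorphisms do so.  Our main result is the following.

\begin{thm}\label{main}
For every $n \geq 4$ there are simple homotopy equivalent closed smooth $n$-manifolds between which no homotopy equivalence preserves $\nabla$.
\end{thm}

Orientable examples cannot occur in lower dimensions, where simple homotopy equivalence implies diffeomorphism by \cite{tur88} and geometrization.  Theorem \ref{main} follows from Theorems \ref{lens} and \ref{infinite} below, whose proofs are independent of each other.

\subsection{Four-Dimensional Examples}
Fix a power of two $p \geq 8$.  For odd $q > 0$, let $Y_q$ be the lens space $L(p,q)$.  Complex conjugation on $S^3 \subset \bbC^2$ induces an involution of $Y_q$, whose mapping torus $M_q$ is a closed orientable $4$-manifold.

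\begin{thm}\label{lens}
If $q' \equiv \pm q \pmod 8$, then $M_q$ and $M_{q'}$ are simple homotopy equivalent.  For any odd $q, q' > 0$, the following are equivalent.
\begin{enumerate}
\item Some homotopy equivalence $M_q \to M_{q'}$ preserves $\nabla$.
\item $q' \equiv \pm q^{\pm 1} \pmod p$.
\item $M_q$ and $M_{q'}$ are diffeomorphic.
\end{enumerate}
\end{thm}

The smallest example is $p = 16$, $q = 1$, $q' = 9$.  The mechanism is as follows.  The ordinary coproduct cannot see the self-intersections of loops lying in the fibers of $M_q \to S^1$, because one strand can be pushed off the other in the direction of the base.  Reversal exchanges the two strands, so this push is not equivariant.  The self-intersections which survive an equivariant push are those in a single fiber, and they remember the lens space.

\subsection{$h$-Cobordisms and the Transformation Formula}
The same idea applies in general to the two ends of an $h$-cobordism.  Let $L'M$ be the space of non-contractible loops.  Let $\nabla^e$ be the part of $\nabla$ with values in $H^C_*(L'M \times L'M)$, regarded as an operation on $H^C_*(LM)$.  Write $\rho \colon H_* \to H^C_*$ for the natural map and $\tr \colon H^C_* \to H_*$ for the transfer.  A class $\nu \in H_1(L'M)$ determines a homomorphism
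\begin{equation*}
D_\nu \colon H_k(LM) \to H_{k+1-n}(L'M \times L'M)
\end{equation*}
built from the loop product.  Roughly, when a loop $\gamma$ shares its basepoint with a loop $\ell$ of $\nu$, it is sent to $(\bar\ell, \gamma \ell) + (\bar\ell \gamma, \ell)$, the bar denoting reversal.

\begin{thm}\label{formula}
Let $(W; M, M')$ be a compact smooth $h$-cobordism with fundamental group $\pi$, and use it to identify the loop homology of $M'$ with that of $M$.  There is a class $\nu \in H_1(L'M)$, whose image in $H_1(L'B\pi)$ is the Dennis trace of the torsion $\tau(W,M)$, such that
\begin{equation*}
\nabla^e_{M'} = \nabla^e_M + \rho \circ D_\nu \circ \tr .
\end{equation*}
\end{thm}

If $\tau = \tau(W,M)$, then the homotopy equivalence $M' \to M$ has torsion $\pm(\tau - (-1)^n \bar\tau)$, and this combination is all that $\vee$ can detect.  The unoriented coproduct responds to $\tau$ itself.  Choosing $\tau$ so that the combination vanishes, we obtain our last result.

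\begin{thm}\label{infinite}
For every $n \geq 5$ there is an infinite set of closed smooth $n$-manifolds, any two of which are smoothly $h$-cobordant and simple homotopy equivalent, but admit no homotopy equivalence preserving $\nabla$.  For even $n$ they may be taken orientable.
\end{thm}

\subsection{Further Directions}
The phenomenon is special to the prime $2$, since after inverting $2$ the Borel homology of $C$ is a quotient of ordinary homology.  All of our examples have $2$-torsion in their fundamental groups.  We make no claim about simply connected manifolds, or about different smooth structures on one topological manifold.

Theorem \ref{formula} only treats homotopy equivalences coming from $h$-cobordisms.  We expect the general formula to involve a trace from hermitian $K$-theory, and it would be interesting to know whether $\nabla$ detects any of Cappell's splitting obstructions.

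\subsection{Notation}
All homology and cohomology has coefficients in $\bbF_2$.  Loops are parametrized by $\bbR/\bbZ$, and $\bar\gamma(\theta) = \gamma(-\theta)$.  For $g \in \pi_1 X$, we write $L_g X$ for the component of $LX$ given by the conjugacy class of $g$.  The unit interval is $I$.

\section{Preliminaries}
\subsection{Borel Homology}
For a $C$-space $X$, put $X_{hC} = EC \times_C X$ and $H^C_*(X) = H_*(X_{hC})$.  An equivariant map from a free $C$-complex $Z$ to $X$ determines a homotopy class of maps $Z/C \to X_{hC}$.  The composites $Z \to Z/C \to X_{hC}$ and $Z \to X \to X_{hC}$ are homotopic.

If $Z$ is a closed smooth manifold with a free involution, we get a class $[Z/C] \in H^C_*(X)$ with $\tr [Z/C] = [Z]$.  Every class has this form.  Indeed, by Thom's theorem \cite{tho54} it is carried by a closed manifold mapping to $X_{hC}$, and we take $Z$ to be the induced double cover.

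Equivariant maps out of $Z$ are sections of a bundle over $Z/C$.  So if the target is a smooth $C$-manifold, they can be made transverse to an invariant submanifold by a small equivariant homotopy, and the usual relative versions hold.

\subsection{Whitehead Torsion and the Dennis Trace}\label{torsion}
We use two facts from \cite[\S\S 10-11]{mil66}.  Let $M$ be a closed connected smooth $n$-manifold with fundamental group $\pi$.  If $n \geq 5$, every $\tau \in \Wh(\pi)$ is the torsion $\tau(W,M)$ of a smooth $h$-cobordism $(W;M,M')$.  The induced equivalence $M' \to M$ is simple if and only if
\begin{equation}\label{simple}
\bar\tau = (-1)^n \tau ,
\end{equation}
where the involution on $\Wh(\pi)$ is induced by $g \mapsto (-1)^{w_1(g)} g^{-1}$.

The Dennis trace is a natural homomorphism $K_1(\bbZ[\pi]) \to HH_1(\bbF_2[\pi]) \cong H_1(LB\pi)$ which sends a unit $\eta$ to $\eta^{-1} \otimes \eta$.  The units $\pm g$ land in the component of contractible loops, so it induces
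\begin{equation*}
\DT \colon \Wh(\pi) \to H_1(L'B\pi).
\end{equation*}
Given a homomorphism $\epsilon \colon \pi \to \bbF_2$ and $1 \neq g \in \pi$, let $\epsilon_g \colon H_1(L'B\pi) \to \bbF_2$ be the map which projects to $L_g B\pi$, evaluates loops at $0$, and applies $\epsilon$.  On a Hochschild chain $h \otimes h'$, its value is $\epsilon(h')$ if $hh'$ is conjugate to $g$, and zero otherwise.  Let $\p_\epsilon$ be the linear map of $\bbF_2[\pi]$ with $\p_\epsilon h = \epsilon(h) h$.  Then for a unit $\eta$,
\begin{equation}\label{dt}
\epsilon_g (\DT \eta) = \sum_{h \text{ conjugate to } g} \big( \text{coefficient of $h$ in } \eta^{-1} \cdot \p_\epsilon \eta \big).
\end{equation}

\section{The Unoriented Coproduct}

Let $Q$ be a Riemannian $d$-manifold which is closed or has cylindrical ends.  Let $\Theta = \Theta(Q)$ be the space of pairs $(\alpha, \beta)$ of paths in $Q$, where $\alpha$ runs from some point $x$ to some point $y$ and $\beta$ runs from $y$ back to $x$.  Let
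\begin{equation*}
e \colon \Theta \to Q \times Q, \qquad e(\alpha, \beta) = (x,y).
\end{equation*}
Reversing both paths gives an action of $C$ on $\Theta$, and $e$ is equivariant for the action exchanging the factors of $Q \times Q$.  The normal bundle of the diagonal $\Delta$ is a $C$-vector bundle, so there is a Thom class $U \in H^d_C(Q \times Q, Q \times Q - \Delta)$.

Let $\cN \subset \Theta$ be the preimage of a thin open metric neighborhood of $\Delta$.  For a point of $\cN$, we close up $\alpha$ and $\beta$ along the short geodesic between $x$ and $y$.  We base both loops at the midpoint of the geodesic, and give each half of it a third of the time.  This defines an equivariant map
\begin{equation*}
\cut \colon \cN \to LQ \times LQ,
\end{equation*}
where $C$ reverses both loops in the target.  Let $\Theta_0 \subset e^{-1}\Delta$ consist of the pairs in which $\alpha$ or $\beta$ is constant.

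\begin{const}
Let $M$ be a closed $n$-manifold.  The map
\begin{equation*}
\spl \colon LM \times I \to \Theta(M), \qquad \spl(\gamma, u) = \big( \gamma|_{[-u/2, \, u/2]}, \ \gamma|_{[u/2, \, 1-u/2]} \big)
\end{equation*}
is equivariant, with $C$ acting trivially on $I$.  It carries $LM \times \p I \cup M \times I$ into $\Theta_0$.  We define $\nabla$ to be the composite
\begin{align*}
H^C_k(LM, M) & \xrightarrow{\spl_*(- \times [I])} H^C_{k+1}(\Theta, \Theta_0) \xrightarrow{e^*U \cap -} H^C_{k+1-n}(\cN, \Theta_0) \\
& \xrightarrow{\ \cut_* \ } H^C_{k+1-n}(LM \times LM, \, M \times LM \cup LM \times M).
\end{align*}
For the cap product, we use chains on $\Theta_{hC}$ which are small with respect to the open cover $\{\cN, \Theta - e^{-1}\Delta\}$, and a cocycle for $e^*U$ vanishing on the second set.  Capping with it sends small chains to chains in $\cN_{hC}$, and preserves the subcomplex of chains in $(\Theta_0)_{hC}$.
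\end{const}

Any two metrics are joined by a path of metrics, so $\nabla$ is independent of the metric and is preserved by diffeomorphisms.  The same construction in ordinary homology gives the loop coproduct $\vee$, and $\nabla \rho = \rho \vee$.  (In \cite{hw23} loops are cut at the times $0$ and $u$.  Rotating by $u/2$ gives a homotopy between the two conventions.)

\subsection{The Essential Part}
The space $L'M \times L'M$ is a union of components of $LM \times LM$ and misses $M \times LM \cup LM \times M$.  Projecting to it, we obtain from $\nabla$ an operation
\begin{equation*}
\nabla^e \colon H^C_k(LM) \to H^C_{k+1-n}(L'M \times L'M),
\end{equation*}
and similarly $\vee^e$.  A homotopy equivalence which preserves $\nabla$ also preserves $\nabla^e$.

Call the points of $e^{-1}\Delta \subset \Theta(Q)$ \emph{coincidences}, and call a coincidence \emph{essential} if neither of its two loops is contractible.  The essential coincidences form a closed set $K \subset \Theta$.  The open set $\cN' = \cut^{-1}(L'Q \times L'Q)$ meets $e^{-1}\Delta$ exactly in $K$.

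\begin{defn}
Let $P$ be a compact manifold, possibly with corners.  A map $G \colon P \to \Theta(Q)$ is \emph{admissible} if $G(\p P)$ misses $K$.  Its intersection class $\cI(G)$ is the image of $G_*[P, \p P]$ under
\begin{equation*}
H_*(\Theta, \Theta - K) \cong H_*(\cN', \cN' - K) \xrightarrow{e^*U \cap -} H_{*-d}(\cN') \xrightarrow{\cut_*} H_{*-d}(L'Q \times L'Q).
\end{equation*}
If $P$ has a free involution and $G$ is equivariant, the same recipe applied to the fundamental class of $P/C$ defines $\cI^C(G) \in H^C_*(L'Q \times L'Q)$.
\end{defn}

\begin{lemma}\label{count}
Intersection classes have the following properties.
\begin{enumerate}
\item They are invariant under homotopies through admissible (equivariant) maps, and additive when $P$ is divided into admissible pieces.  The restriction of any map $P \to \Theta$ to $\p P$ has intersection class zero.
\item If $eG$ is smooth and transverse to $\Delta$ near $V = G^{-1}K$, then $V$ is a closed manifold, $\cI(G) = [V]$ and $\cI^C(G) = [V/C]$.  Here $V$ maps to $L'Q \times L'Q$ by its two loops.
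\item For a family $\gamma \colon Z \to LM$ on a closed manifold, $\vee^e[Z] = \cI(\spl \circ (\gamma \times I))$.  For an equivariant family on a free $C$-manifold, $\nabla^e[Z/C] = \cI^C(\spl \circ (\gamma \times I))$.
\end{enumerate}
\begin{proof}
Part (1) holds already in $H_*(\Theta, \Theta - K)$.  In (2), the class $U$ pulls back to the Thom class of the normal bundle of $V$, or of $V/C$, and capping the fundamental class with it gives $[V]$, or $[V/C]$.  Part (3) follows by comparing the definitions, since $\Theta_0$ misses $K$.
\end{proof}
\end{lemma}

A homotopy of the endpoint map $eG$ lifts to a homotopy of $G$: we attach the tracks of $x$ and $y$ to both paths, allotting them an amount of time which starts at zero.  We call this \emph{dragging} the endpoints.  It respects equivariance.  Since admissibility is an open condition, the transversality in (2) can always be arranged in this way.

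\subsection{Relation to Previous Work}
Our construction is the one of Hingston and Wahl \cite{hw23}, carried out on Borel constructions.  The Borel homology of $LM$ for the action of the whole group $O(2)$ is the subject of dihedral homology; see \cite{ung16}.  The idea that the diagonal of a manifold carries a $C$-equivariant refinement of the trace of its torsion appears in the study of Poincar\'e diagonals \cite{kn22}, and is pointed out in the introduction to \cite{ns24}.  We do not use that theory.  What we add is an operation on loop homology which detects information of this kind, and the examples in which it does.

\section{Mapping Tori of Lens Spaces}

In this section we prove Theorem \ref{lens}.  Let $\zeta = e^{2\pi i/p}$.  The lens space $Y = Y_q$ is the quotient of $S^3$ by the group generated by $t(z_1, z_2) = (\zeta z_1, \zeta^q z_2)$, and $c(z_1, z_2) = (\bar z_1, \bar z_2)$ induces an involution of $Y$.  We have
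\begin{equation*}
M_q = (Y \times \bbR/2\bbZ) \big/ \big( (z,s) \sim (cz, s+1) \big), \qquad \pi_1 M_q = \langle t, r \mid t^p = 1, \ rtr^{-1} = t^{-1} \rangle .
\end{equation*}
The elements of finite order are the powers of $t$, the conjugates of $t^j$ are $t^{\pm j}$, and the class $[t] \in H_1(M_q)$ is nonzero.

\begin{prop}\label{she}
If $q' \equiv \pm q \pmod 8$, then $M_q$ and $M_{q'}$ are simple homotopy equivalent.
\begin{proof}
One of $\pm qq'$ is $1$ modulo $8$, and hence a square modulo $p$.  So there is a homotopy equivalence $f \colon Y_q \to Y_{q'}$.  The maps $fc$ and $cf$ have the same degree and the same effect on fundamental groups, so they are homotopic.  For both facts, see \cite[\S 29]{coh73}.

Choose smooth triangulations for which $c$ is simplicial, and make $f$ and the homotopy cellular.  Define $M_q \to M_{q'}$ by using $f \times \operatorname{id}$ at double speed on the first half of the cylinder $Y_q \times I$, and the homotopy, inside one fiber, on the second half.  This is a homotopy equivalence.  The based cellular chain complex of the universal cover of $M_q$ has a subcomplex induced from that of $Y_q$, and the quotient is the suspension of this subcomplex.  On both, our map is induced by $f$.  By additivity its torsion is $i_*\tau(f) - i_*\tau(f) = 0$, where $i$ is the inclusion of the fiber.
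\end{proof}
\end{prop}

\subsection{Reduction to the Fiber}
Let $g = t^l$ with $l$ odd.  The double cover $Y \times \bbR/2\bbZ \to M_q$ corresponds to the centralizer of $g$, so it induces a homeomorphism on the components $L_g$.  It follows that the inclusion of the loops lying in fibers,
\begin{equation*}
L_g Y \times \bbR/2\bbZ \to L_g M_q,
\end{equation*}
is a homotopy equivalence.  It is equivariant for the involution $(\gamma, s) \mapsto (c \circ \bar\gamma, s+1)$ of the source.  Every class in $H^C_*(L_g M_q)$ is therefore represented by an equivariant map
\begin{equation*}
(\gamma, s) \colon Z \to L_g Y \times \bbR/2\bbZ
\end{equation*}
from a closed free $C$-manifold.  We may suppose that $s$ is smooth with $0$ as a regular value.  Put $Z_0 = s^{-1}(0)$, so that $[Z_0] \in H_*(L_g Y)$.

\begin{lemma}\label{fiber}
We have $\nabla^e [Z/C] = \rho \, i_* \vee^e [Z_0]$, where $\vee^e$ is computed in $Y$ and $i_*$ is induced by the inclusion of the fiber.
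\begin{proof}
Consider $\spl \circ (\gamma \times I)$ on $Z \times I$.  The involution carries $Z_0$ to the disjoint submanifold $Z_1 = s^{-1}(1)$.  So by dragging endpoints equivariantly within the fibers, we may assume that the restriction $Z_0 \times I \to \Theta(Y)$ is transverse.  Let $V_0$ be its manifold of essential coincidences.

Now drag $x$ through a distance $\frac{1}{10} \sin \pi s$ in the direction of the base circle, and $y$ through the distance $-\frac{1}{10} \sin \pi s$.  The involution exchanges $x$ with $y$ and changes the sign of $\sin \pi s$, so this is equivariant.  It is admissible, because for $u \in \p I$ one of the two paths is a short segment.  Afterwards, coincidences occur only where $\sin \pi s = 0$, that is, over $Z_0 \sqcup Z_1$.  Since $\sin \pi s$ vanishes transversely, the new map is transverse in $M_q$.  Its essential coincidences are $V_0$ and the image of $V_0$ under the involution.  The claim follows from Lemma \ref{count}.
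\end{proof}
\end{lemma}

\subsection{The Computation}
For $2 \leq j \leq p-1$, the component $L_{g^j}M_q \times L_{g^{1-j}}M_q$ of $L'M_q \times L'M_q$ is invariant under reversal.  These components are distinct: if $j' \neq j$ gave the same one, we would have both $j' \equiv -j$ and $j' \equiv 2-j$ modulo $p$.

Given $\omega \in H^C_4(L_g M_q)$, project $\nabla^e \omega$ to the $j$th component and evaluate the first loop at $0$.  Evaluation at $0$ is invariant under reversal, so the result is a class in $H_1(M_q)$.  By Lemma \ref{fiber} it comes from the fiber, and hence equals $\kappa_\omega(j) [t]$ for some $\kappa_\omega(j) \in \bbF_2$.  Let
\begin{equation*}
S_q(g) = \{ \kappa_\omega \mid \omega \in H^C_4(L_g M_q) \},
\end{equation*}
a vector space of functions on $\{2, \dots, p-1\}$.  For a positive integer $a$, put
\begin{equation*}
\delta_a(j) = \lfloor aj/p \rfloor - \lfloor a(j-1)/p \rfloor \bmod 2 .
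\end{equation*}
The computation inside the lens space in the next proof follows Naef \cite{nae21}.

\begin{prop}\label{span}
Let $a \equiv l$ and $b \equiv ql \pmod p$ be coprime positive integers.  Then $S_q(t^l)$ is spanned by $\delta_a + \delta_b$ and the constant function $1$.
\begin{proof}
Let $\phi(\theta)$ be the diagonal matrix with entries $e^{2\pi i a\theta/p}$ and $e^{2\pi i b\theta/p}$, so that $\phi(j) = g^j$ for integers $j$.  For $z \in Y$, let $\gamma_z \in L_g Y$ be the loop $\theta \mapsto \phi(\theta) z$.  This family defines a class $\xi_{a,b} \in H_3(L_g Y)$.  Since $c \circ \bar\gamma_z = \gamma_{cz}$, the map $(z,s) \mapsto (\gamma_z, s)$ is an equivariant family on $Z = Y \times \bbR/2\bbZ$, with $[Z_0] = \xi_{a,b}$.

We compute $\vee^e \xi_{a,b}$.  A point $(z,u)$ with $0 < u < 1$ is a coincidence with loops of classes $g^j$ and $g^{1-j}$ exactly when $\phi(u-j)$ fixes a lift $(z_1, z_2)$ of $z$.  The numbers $a(u-j)$ and $b(u-j)$ cannot both lie in $p\bbZ$, since $a$ and $b$ are coprime and $u$ is not an integer.  So the solutions consist of a copy of the circle $\{z_2 = 0\}$ for each $u$ with $a(j-u) \in p\bbZ$, and a copy of $\{z_1 = 0\}$ for each $u$ with $b(j-u) \in p\bbZ$.

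These circles are cut out transversely.  Along one of the first kind, varying $u$ separates the endpoints in the direction of the circle, and varying $z_2$ separates them in the normal plane because $e^{2\pi i b(u-j)/p} \neq 1$.  The second kind is symmetric.  Evaluation maps each circle homeomorphically onto a core circle of $Y$, which generates $H_1(Y)$.  For $2 \leq j \leq p-1$, the number of circles is $\delta_a(j) + \delta_b(j)$ modulo $2$.  By Lemma \ref{fiber}, the class $[Z/C]$ has $\kappa = \delta_a + \delta_b$.

The pair $(a, b+ap)$ also satisfies the hypotheses.  As $a$ is odd, it gives the function $\delta_a + \delta_b + 1$.  Thus $\xi_{a,b}$ and $\xi_{a,b+ap}$ are distinct.  Both are nonzero, since they evaluate to $[Y]$.  On the other hand, the Serre spectral sequence of $\Omega S^3 \to L_g Y \to Y$ gives $\dim H_3(L_g Y) \leq 2$.  So the two classes are a basis.  By Lemma \ref{fiber}, $\kappa_\omega$ is always a linear function of the class $[Z_0] \in H_3(L_g Y)$, and the result follows.
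\end{proof}
\end{prop}

It remains to recover the weights from these functions.  The following is a form of Weber's theorem on the signs of cyclotomic units, and we include a proof.

\begin{lemma}\label{weber}
Let $a_1, \dots, a_4$ be odd positive integers such that $\sum_i \delta_{a_i}$ is constant on $\{2, \dots, p-1\}$.  Then each element of $(\bbZ/p)^\times / \pm 1$ occurs an even number of times among the $a_i$.
\begin{proof}
For odd $j$, let $\sigma(j) = \lfloor j/p \rfloor \bmod 2$.  This depends only on $j$ modulo $2p$, and
\begin{equation}\label{sigma}
\sigma(-j) = \sigma(j+p) = \sigma(j) + 1 .
\end{equation}
By hypothesis, $\sum_i \sigma(a_i j)$ is constant on the odd $j$ between $1$ and $p-1$.  It is unchanged by $j \mapsto j + p$, because there are four terms.  So it is constant on all odd $j$.

Restrict all functions to the subgroup of $(\bbZ/2p)^\times$ generated by $5$, and let $T$ be the operator $(Th)(j) = h(5j)$.  Write $a_i \equiv \pm 5^{e_i} \pmod p$ with $0 \leq e_i < p/4$.  By \eqref{sigma}, the function $j \mapsto \sigma(a_i j)$ differs from $T^{e_i}\sigma$ by a constant.  Hence $P(T)\sigma$ is constant, where $P(T) = \sum_i T^{e_i} \in \bbF_2[T]$.  We must show that $P = 0$.

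Since $5^{p/4} \equiv 1 + p \pmod{2p}$, we have
\begin{equation*}
(1+T)^{p/4} \sigma = (1 + T^{p/4}) \sigma = 1 .
\end{equation*}
If $P \neq 0$, write $P = (1+T)^m P_1$ with $P_1(1) = 1$ and $m < p/4$.  The operator $(1+T)^{p/4 - m}$ kills constants, but sends $P(T)\sigma$ to $P_1(T) 1 = 1$.  This is a contradiction.
\end{proof}
\end{lemma}

\begin{proof}[Proof of Theorem \ref{lens}]
The first assertion is Proposition \ref{she}.  Exchanging $z_1$ with $z_2$ and conjugating $z_2$ both commute with $c$, so (2) implies (3).  We have seen that (3) implies (1).

Suppose that $f \colon M_q \to M_{q'}$ preserves $\nabla$.  On fundamental groups it sends $t$ to $t^l$ for some odd $l$, so $f_*[t] = [t]$ and $S_q(t) = S_{q'}(t^l)$.  Choose coprime positive integers $a \equiv l$ and $b \equiv q'l$ modulo $p$.  By Proposition \ref{span}, the function $\delta_1 + \delta_q + \delta_a + \delta_b$ is constant.  By Lemma \ref{weber}, the residues $1, q, l, q'l$ agree in pairs up to sign.  The three possible pairings give $q \equiv \pm 1 \equiv \pm q'$, or $q' \equiv \pm q$, or $q' \equiv \pm q^{-1}$.  So (1) implies (2).
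\end{proof}

\section{The Transformation Formula}

We turn to Theorem \ref{formula}.  The operation $D_\nu$ is the essential part of the correction term in \cite{ns24}.  The use of a deformation retraction and its fixed points to produce such a term is due to Kenigsberg and Porcelli \cite{kp24}.  The new step is Lemma \ref{halves}.

\begin{const}
Represent $\nu \in H_1(L'M)$ and $\xi \in H_k(LM)$ by maps $\ell \colon F \to L'M$ and $\gamma \colon Z \to LM$ from closed manifolds, whose evaluations at $0$ are transverse.  The fiber product $Z \times_M F$ is a closed manifold of dimension $k+1-n$ with two maps
\begin{equation*}
(\bar\ell, \gamma\ell), \ (\bar\ell\gamma, \ell) \colon Z \times_M F \to LM \times LM .
\end{equation*}
Define $D_\nu(\xi)$ by adding the two images of the fundamental class and projecting to $L'M \times L'M$.  The class of the fiber product is the cap product of $\xi \times \nu$ with the Thom class of the diagonal, so the result depends only on $\nu$ and $\xi$.
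\end{const}

Reversal carries $D_\nu(\xi)$ to $D_{\bar\nu}(\bar\xi)$, because the two orders of concatenating a pair of loops are freely homotopic.  Classes in the image of the transfer are fixed by reversal, so
\begin{equation}\label{rev}
\rho \circ D_\nu \circ \tr = \rho \circ D_{\bar\nu} \circ \tr .
\end{equation}

\subsection{Fixed Points}
Let $(W; M, M')$ be a compact smooth $h$-cobordism, which we picture with $M'$ at the bottom and $M$ at the top.  Attach infinite collars to obtain a manifold $Q \supset W$.  Choose disjoint bicollars $M' \times [-2,2]$ and $M \times [-2,2]$ in $Q$, meeting $W$ in $M' \times [0,2]$ and $M \times [-2,0]$.  We call their second coordinate the height.  Let $\varphi_s$ be the flow of an upward vertical vector field supported in the bicollars, with unit speed at heights between $-1$ and $1$.

Let $r_s$ be a strong deformation retraction of $W$ onto $M$, and define $R_s \colon W \to Q$ by
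\begin{equation*}
R_s = \varphi_s \quad (0 \leq s \leq 1), \qquad R_s = \varphi_1 \circ r_{s-1} \quad (1 \leq s \leq 2).
\end{equation*}
For every $s > 0$ we have
\begin{equation}\label{push}
R_s(W) \cap M' = \emptyset, \qquad R_s(M) \cap W = \emptyset, \qquad R_2(W) \cap W = \emptyset .
\end{equation}
If $R_s(w) = w$, the track of $w$ up to time $s$ is a loop $\ell$.  The pairs $(w,s)$ for which $\ell$ is not contractible form a compact set $F \subset \operatorname{int} W \times (1,2)$.  After a small perturbation of $R$ near this set, it is a transversely cut out closed $1$-manifold.  Put
\begin{equation*}
\nu = [F] \in H_1(L'Q) \cong H_1(L'M).
\end{equation*}

This is the one-parameter fixed point class of $r$, with the contractible Nielsen class discarded.  Indeed, near $M'$ the flow is the usual inward push used to count fixed points on a manifold with boundary, and near $M$ all fixed points have short tracks however far we flow.  The class is computed by the following theorem.

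\begin{thm}[Geoghegan-Nicas]\label{gn}
Let $r$ be a strong deformation retraction of an $h$-cobordism $W$ onto its end $M$, and let $\pi = \pi_1 W$.  The image in $H_1(L'B\pi)$ of the one-parameter fixed point class of $r$ is $\DT(\tau(W,M))$.
\end{thm}

This is the mod $2$ reduction of \cite[Theorem 7.2]{gn94a}.  The description of the fixed point class by circles of fixed points is in \cite[\S 1]{gn94b}, and the geometric form of the theorem is recalled in the introduction to \cite{kp24}.  Depending on conventions the tracks may have to be reversed, which by \eqref{rev} has no effect on Theorem \ref{formula}.

\subsection{Comparing the Two Ends}
Let $\omega = [Z/C] \in H^C_k(LM)$.  Using a deformation retraction onto $M'$, extend the family $Z \to LM$ to an equivariant family
\begin{equation*}
\gamma \colon Z \times [0,1] \to LW, \qquad (z,t) \mapsto \gamma_{z,t},
\end{equation*}
which lies in $M'$ for $t = 0$, is the given family for $t = 1$, and is independent of $t$ near both ends.  Define
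\begin{equation*}
G \colon Z \times I \times [0,1] \times [0,2] \to \Theta(Q)
\end{equation*}
by letting $G(z,u,t,s)$ be $\spl(\gamma_{z,t}, u)$ with the endpoint $x$ dragged along its track to $R_s(x)$.  The endpoint $y$ stays where it is, in $W$.

By \eqref{push}, there are no coincidences on the face $s = 2$, and none on the faces $t = 0, 1$ unless $s = 0$.  On the faces $u = 0, 1$ we have $x = y$ before dragging, so a coincidence is a fixed point of $R_s$, and one of its two loops is the track or its reverse.  The essential coincidences on these two faces therefore lie in their interiors.  Let $P$ be the part of the boundary given by
\begin{equation*}
P = \{ t = 0, \, s \leq 1 \} \cup \{ s = 0 \} \cup \{ t = 1, \, s \leq 1 \} .
\end{equation*}
Then $G$ is admissible on $P$ and on the faces $u = 0, 1$, and has no other essential coincidences on the boundary.  By Lemma \ref{count},
\begin{equation}\label{faces}
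\cI(G|_P) = \cI(G|_{u=0}) + \cI(G|_{u=1}) .
\end{equation}
This is an equation in ordinary homology, since $G$ is not equivariant for $s > 0$.

\begin{lemma}\label{sides}
The right-hand side of \eqref{faces} is $D_\nu(\tr \omega)$.
\begin{proof}
On the face $u = 0$, the endpoints are $(R_s(w), w)$ with $w = \gamma_{z,t}(0)$.  By \eqref{push}, this face stays admissible under any homotopy of $\gamma$ keeping its ends in $M'$ and $M$.  So we may assume that $w \colon Z \times [0,1] \to W$ is transverse to $F \to W$.  Then $\cI(G|_{u=0})$ is the essential part of the class of
\begin{equation*}
(\bar\ell, \gamma\ell) \colon (Z \times [0,1]) \times_W F \to LQ \times LQ .
\end{equation*}
This class is also unchanged by homotopies of the family $\ell$ keeping its basepoints in the interior of $W$.

Deform $\gamma$ so that its basepoints enter a thin collar of $M$ only for $t$ near $1$, and so that it crosses this collar as the product of the family $\gamma_{z,1}$ with an interval.  Deform $\ell$ into an interior slice of the collar.  The fiber product becomes $Z \times_M F$, and we obtain the first term of $D_\nu[Z]$.

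On the face $u = 1$, the same argument applies with the loops $(\bar\ell\gamma, \ell)$, and with $\gamma$ rotated by a half turn.  Rotation is homotopic to the identity, so this gives the second term.  Finally, $[Z] = \tr \omega$.
\end{proof}
\end{lemma}

\begin{lemma}\label{halves}
We have $\rho \, \cI(G|_P) = \nabla^e_M \, \omega + \nabla^e_{M'} \, \omega$.
\begin{proof}
Put $X = Z \times I$, a free $C$-manifold.  The middle piece $\{s=0\}$ of $P$ is $X \times [0,1]$, and $G$ is equivariant there.  At its two ends it restricts to the maps $X \to \Theta(M')$ and $X \to \Theta(M)$ which define the two unoriented coproducts.  Make these two maps equivariantly transverse in $M'$ and $M$, absorbing the homotopies near $t = 0$ and $t = 1$.  If $V'$ and $V$ are their manifolds of essential coincidences, then
\begin{equation*}
\nabla^e_{M'} \, \omega = [V'/C], \qquad \nabla^e_M \, \omega = [V/C] .
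\end{equation*}

On the piece $\{t = 1, \, s \leq 1\}$, the map $G$ is obtained from $X \to \Theta(M)$ by placing the endpoints at heights $(s, 0)$.  Choose a smooth function $\psi \colon X \to (-\frac12, \frac12)$ which changes sign under the involution and whose restriction to $V$ has $0$ as a regular value.  Such a function is a generic small section of a line bundle on $X/C$.  Drag the endpoints vertically to heights
\begin{equation*}
(s + \psi, \, -\psi) .
\end{equation*}
For $s = 0$ this is an equivariant deformation, and we taper it off equivariantly on the middle piece near $t = 1$.  The deformation is admissible: the two heights stay different for $s = 1$, and for $u \in \p I$ one of the paths stays in a vertical segment.

The essential coincidences on the piece $t = 1$ are now the points of $V$ with $s = -2\psi$.  They form a copy of
\begin{equation*}
V_- = \{ v \in V \mid \psi(v) \leq 0 \} .
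\end{equation*}
The map is transverse in $Q$ both on this piece and on its edge $s = 0$.  The two loops at a point of $V_-$ agree with those at the same point of $V$ up to a vertical homotopy, which is constant over $\p V_-$.  We do the same at $t = 0$, obtaining $V'_- \subset V'$.

Finally, make the middle piece transverse by a small equivariant homotopy which is constant at $t = 0, 1$.  Its essential coincidences form a compact free $C$-manifold $V''$ with boundary $\p V'_- \sqcup \p V_-$.  By Lemma \ref{count}, $\cI(G|_P)$ is the class of the closed manifold
\begin{equation*}
V'_- \cup V'' \cup V_- .
\end{equation*}
This manifold lies in the free $C$-complex $A = V' \cup V'' \cup V$, and its map to $L'Q \times L'Q$ extends, up to homotopy, to an equivariant map on $A$.  So we may compute $\rho \, \cI(G|_P)$ from its image in $A/C$.  There $V''$ covers $V''/C$ twice and contributes zero.  The pieces $V_-$ and $V'_-$ are fundamental domains for the involutions of $V$ and $V'$, so they contribute $[V/C]$ and $[V'/C]$.
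\end{proof}
\end{lemma}

\begin{proof}[Proof of Theorem \ref{formula}]
Apply $\rho$ to \eqref{faces}, and use Lemmas \ref{sides} and \ref{halves}.  The image of $\nu$ is identified by Theorem \ref{gn}.
\end{proof}

\section{Infinite Families}

To prove Theorem \ref{infinite}, we need torsions which satisfy \eqref{simple} and have a nonzero Dennis trace, together with a class on which the trace acts nontrivially.

\subsection{A Unit of the Dihedral Group Ring}
Let $D = \langle x, y \mid x^8 = y^2 = (xy)^2 = 1 \rangle$.  Define homomorphisms $\epsilon, \chi \colon D \to \bbF_2$ by
\begin{equation*}
\epsilon(x) = 1, \quad \epsilon(y) = 0, \qquad \chi(x) = 0, \quad \chi(y) = 1 .
\end{equation*}
In $\bbZ[D]$, put
\begin{equation*}
\eta = A + By, \qquad A = 1 - x + x^5, \qquad B = (1 - x^4)(1 + x^2) .
\end{equation*}

\begin{lemma}\label{unit}
The element $\eta$ is a unit, and its class in $\Wh(D)$ has the following properties.
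\begin{enumerate}
\item It is fixed by the involution $g \mapsto g^{-1}$.
\item It is negated by the involution $g \mapsto (-1)^{\epsilon(g)} g^{-1}$.
\item $\epsilon_x(\DT \eta) = 1$.
\end{enumerate}
\begin{proof}
Write a star for the involution $g \mapsto g^{-1}$.  Then $(A + By)(A^* - By) = AA^* - BB^*$, which is the central element
\begin{equation*}
v(x) = -1 + 2x^4 - (x + x^7)(1 - x^4) .
\end{equation*}
We have $v(x) v(-x) = (5 - 4x^4) - (4 - 4x^4) = 1$.  So $\eta$ is a unit, with inverse $v^{-1}(A^* - By)$.

Since $\eta^* = A^* + By$ and $x^2 B^* = B$, conjugation by $xy$ carries $\eta^*$ to $\eta$.  This proves (1).

It follows that the involution in (2) sends the class of $\eta$ to that of $\eta'$, the image of $\eta$ under the automorphism $x \mapsto -x$, $y \mapsto y$.  In a one-dimensional complex representation of $D$, both $\eta$ and $\eta'$ act as $1$.  In the representation induced from a character $\lambda$ of $\langle x \rangle$, their determinants are $\lambda(v(x))$ and $\lambda(v(-x))$.  So $\eta\eta'$ has determinant $1$ in every irreducible representation, and lies in $SK_1(\bbZ[D])$.  This group is trivial for dihedral groups \cite{mag78}, which proves (2).

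For (3) we use \eqref{dt}.  Modulo $2$, we have $\p_\epsilon \eta = x(1 + x^4)$, and both $A^*$ and $v^{-1}$ are congruent to $1$ modulo $1 + x^4$.  Since $(1 + x^4)^2 = 0$, the part of $\eta^{-1} \p_\epsilon \eta$ supported on $\langle x \rangle$ is
\begin{equation*}
v^{-1} A^* x (1 + x^4) = x + x^5 .
\end{equation*}
The conjugates of $x$ are $x$ and $x^7$, and their coefficients add up to $1$.
\end{proof}
\end{lemma}

\subsection{The Manifolds}
Let $H$ be Houghton's group of those permutations of three copies of the natural numbers which are eventually a translation on each copy.  It is finitely presented \cite{bro87}.  For $i \geq 1$, let $h_i \in H$ be a product of $i$ disjoint transpositions.  These involutions are pairwise non-conjugate.

\begin{const}
Fix $n \geq 5$.  Let $\Gamma = (D \times H) * \bbZ$, and extend $\epsilon$ and $\chi$ to $\Gamma$ through its projection to $D$.  Since $n - 1 \geq 4$, there is a closed smooth $(n-1)$-manifold $N$ with fundamental group $\Gamma$ and $w_1(N) = \chi + n\epsilon$.  Let $N_0 \to N$ be the double cover determined by $\chi$, and let
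\begin{equation*}
M = (N_0 \times S^1) / (\text{deck transformation} \times \text{complex conjugation}) .
\end{equation*}
Then $w_1(M) = n\epsilon$ and $\pi = \pi_1 M = \langle \mu \rangle \rtimes \Gamma$.  Here $\mu$ is the class of the circle, and $g \in \Gamma$ inverts $\mu$ if $\chi(g) = 1$ and commutes with it otherwise.  We extend $\epsilon$ to $\pi$ by $\epsilon(\mu) = 0$.

Define embeddings $j_i \colon D \to \pi$ by $j_i(g) = (g, h_i^{\epsilon(g)})$, and put $x_i = j_i(x)$.  For $m \geq 1$, let $M^{(m)}$ be the other end of an $h$-cobordism on $M$ with torsion
\begin{equation*}
\tau_m = \sum_{i=1}^m (j_i)_* [\eta] \in \Wh(\pi) .
\end{equation*}
\end{const}

By Lemma \ref{unit}, using (1) for even $n$ and (2) for odd $n$, the torsion $\tau_m$ satisfies \eqref{simple}.  So the manifolds $M^{(m)}$ are all $h$-cobordant and simple homotopy equivalent to one another.  They are orientable when $n$ is even.

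Every nontrivial element of the free product $\Gamma$ has infinitely many conjugates.  Hence $\langle \mu \rangle$ is the set of elements of $\pi$ with finitely many conjugates.  It follows that every automorphism of $\pi$ preserves the conjugacy class $\{\mu^{\pm 1}\}$, and also the centralizer $\pi_0 = \pi_1(N_0 \times S^1)$ of $\mu$.

\begin{defn}
Let $X$ be a closed manifold with fundamental group $\pi$.  Call a component of $(L'X \times L'X)_{hC}$ \emph{even} if both of its loops represent elements of $\pi_0$.  Let $d(X)$ be the number of even components to which $\nabla^e \omega$ has nonzero projection for some $\omega \in H^C_*(L_\mu X)$.
\end{defn}

By the preceding remarks, $d(X)$ is well defined, and it is invariant under homotopy equivalences preserving $\nabla$.

\begin{lemma}\label{zero}
We have $d(M) = 0$.
\begin{proof}
As $\pi_0$ is the centralizer of $\mu$, the covering map identifies $L_\mu M$ with $L_\mu(N_0 \times S^1)$.  Consider the subspace of loops whose second coordinate has the form $\theta \mapsto \lambda e^{2\pi i \theta}$.  It is invariant under reversal and its inclusion is a homotopy equivalence, so it carries every class in $H^C_*(L_\mu M)$.  Its loops are embedded in $N_0 \times S^1$.  Therefore, at a coincidence in $M$ with $0 < u < 1$, neither of the two loops lifts to a loop in the double cover.  Such a coincidence does not lie in an even component.
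\end{proof}
\end{lemma}

\begin{prop}\label{unbounded}
We have $m \leq d(M^{(m)}) < \infty$.
\begin{proof}
Let $\nu = [F]$ be the class given by Theorem \ref{formula}.  By that theorem and Lemma \ref{zero}, the even components of $\nabla^e \omega$ in $M^{(m)}$ are those of $\rho D_\nu(\tr \omega)$, for every $\omega \in H^C_*(L_\mu M)$.  The loops of $F$ lie in finitely many conjugacy classes $[g]$.  Since the only conjugates of $\mu$ are $\mu^{\pm 1}$, the class $D_\nu(\tr \omega)$ is supported on the components
\begin{equation}\label{support}
L_{g^{-1}} M \times L_{\mu^{\pm 1} g} M \qquad \text{and} \qquad L_{g^{-1}\mu^{\pm 1}} M \times L_g M .
\end{equation}
So $d(M^{(m)})$ is finite.

For the lower bound, let $Z = N_0 \times S^1$ with the covering involution.  Send a point of $Z$ to the loop which starts there and runs once around $S^1$ at constant speed.  This is an equivariant map $Z \to L_\mu M$, and we take $\omega = [Z/C]$.  Evaluation at $0$ is the double cover $Z \to M$, so $Z \times_M F$ is the induced double cover of $F$.

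Fix $i \leq m$, and consider the component
\begin{equation*}
E_i = L_{x_i} M \times L_{\mu x_i} M .
\end{equation*}
It is even.  It is invariant under reversal, because $y$ inverts both $x_i$ and $\mu x_i$.  Evaluating the first loop at $0$ and applying $\epsilon$ defines a linear form on $H^C_1(E_i)$.  We compute its value on $\rho D_\nu[Z]$.

By \eqref{support}, a circle of $F$ can contribute to $E_i$ only through the first map $(\bar\ell, \gamma\ell)$, with $g$ conjugate to $x_i$, or through the second map $(\bar\ell\gamma, \ell)$, with $g$ conjugate to $\mu x_i$.  To analyze these cases, project to the quotient $\langle \mu \rangle \rtimes D$ of $\pi$.  There the subgroup $\langle \mu, x \rangle$ is abelian of index two, and every element outside it acts on it by inversion.  So the centralizers of $x_i$ and $\mu x_i$ lie in $\pi_0$.  The double cover is therefore trivial over such a circle, and its two sheets carry loops $\gamma$ of classes $\mu$ and $\mu^{-1}$.

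For $g = x_i$, the two sheets give the pairs $(x_i^{-1}, \mu x_i)$ and $(x_i^{-1}, \mu^{-1} x_i)$.  For $g = \mu x_i$, they give $(x_i^{-1}, \mu x_i)$ and $(x_i^{-1}\mu^{-2}, \mu x_i)$.  In each case exactly one sheet lands in $E_i$, as we see in the same quotient.  The value we seek is thus
\begin{equation*}
\epsilon_{x_i}(\DT \tau_m) + \epsilon_{\mu x_i}(\DT \tau_m) .
\end{equation*}
By naturality, $\DT \tau_m$ is supported on elements of finite order, so the second term vanishes.  An element $j_{i'}(g)$ is conjugate to $x_i$ only if $i' = i$ and $g$ is conjugate to $x$ in $D$, as we see by projecting to $D \times H$.  So the first term is $\epsilon_x(\DT \eta)$, which is $1$ by Lemma \ref{unit}.

The components $E_1, \dots, E_m$ are distinct, and hence $d(M^{(m)}) \geq m$.
\end{proof}
\end{prop}

\begin{proof}[Proof of Theorems \ref{infinite} and \ref{main}]
By Proposition \ref{unbounded}, the invariant $d$ takes infinitely many values on the manifolds $M^{(m)}$.  Choosing one manifold for each value proves Theorem \ref{infinite}, and with it Theorem \ref{main} for $n \geq 5$.  The case $n = 4$ is Theorem \ref{lens} with $p = 16$, $q = 1$ and $q' = 9$.
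\end{proof}

\end{document}
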